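# Scattering and the ground state threshold for critical waves outside an obstacle with foci

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the quintic wave equation outside a smooth obstacle of $\mathbb R^3$, without symmetry, allowing rays of geometrical optics to refocus perfectly. All finite energy solutions of the defocusing equation, with Neumann or Dirichlet conditions, scatter outside every star-shaped obstacle. They also scatter outside every non-trapping obstacle whose foci do not form a configuration that we call a focal web. For the focusing Neumann problem we prove the scattering/blow-up dichotomy below the sharp threshold. Outside a convex obstacle this threshold is half the energy of the ground state, as conjectured by Duyckaerts and Lafontaine. For other obstacles it can be strictly smaller.

## 1. Introduction

Let $K\subset\mathbb R^3$ be a compact obstacle with smooth boundary and connected complement $\Omega$. Let $\nu$ be the unit normal to $\partial\Omega$ pointing into $\Omega$. We consider
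$$\partial_t^2u-\Delta u+\iota u^5=0\ \text{ in }\mathbb R\times\Omega,\qquad \vec u(0)=(u_0,u_1)\in\mathcal H=\dot H^1(\Omega)\times L^2(\Omega),\tag{1.1}$$
where $\iota=\pm1$, with the Neumann or the Dirichlet boundary condition. The conserved energy is $E(\vec u)=\frac12\|\vec u\|_{\mathcal H}^2+\frac\iota6\int u^6$. A solution *scatters* if, as $t\to+\infty$ and as $t\to-\infty$, it approaches in $\mathcal H$ a solution of the linear equation.

We begin with the defocusing case $\iota=1$. On $\mathbb R^3$ all solutions scatter [BS, BG]. Outside an obstacle they are global [BLP, BP], and they are conjectured to scatter when $K$ is non-trapping (see [LL]). For the Dirichlet condition, multipliers give this for star-shaped obstacles [BSS] and some generalizations [AS]. For the Neumann condition the boundary terms have no sign. The only large data result we know is that of Duyckaerts and Lafontaine [DL], for radial solutions outside a ball.

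The closest work on general geometries is by Lafontaine and Laurent [LL], for the Dirichlet condition. They treat certain pairs of convex obstacles. They also reduce the conjecture to the absence of solutions with compact flow, assuming that rays never reconcentrate. A similar assumption appears in [La]. It excludes a real difficulty: a wave that concentrates at a focus is redirected there by the nonlinearity, so it might travel from focus to focus forever although every ray escapes.

By a *ray* we mean the projection of a generalized bicharacteristic [MS], [Hö, §24.3]. It is a unit speed curve $\gamma$ in $\overline\Omega$ whose acceleration is $\nu(\gamma)$ times a nonnegative measure carried by the times of contact with $\partial\Omega$. Limits of rays are rays. At a boundary point, a direction is identified with its mirror image. The obstacle is *non-trapping* if, for each ball, the time that a ray spends in it is uniformly bounded.

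**Definition 1.1.** For $x,x'\in\overline\Omega$ and $t>0$, let $\Sigma(x;t,x')\subset S^2$ be the closed set of initial directions of the rays from $x$ that are at $x'$ at time $t$. We call $x'$ a *focus* of $x$ if one of these sets has positive measure. For $F\subset\overline\Omega$, let $\Gamma_F(x)$ be the smallest closed set containing, up to a null set, each $\Sigma(x;t,x')$ with $t>0$ and $x'\in F$. A nonempty set $F$ is a *focal web* if
$$\Gamma_F(x)\cap-\Gamma_F(x)\neq\emptyset\quad\text{for every }x\in F.$$

We use either of the following hypotheses.

- **(C)** There is $p\in C^\infty(\mathbb R^3)$ with $D^2p\ge2I$, and $\partial_\nu p\ge0$ on $\partial\Omega$.
- **(W)** $K$ is non-trapping and there is no focal web.

**Theorem 1.2.** *Let $\iota=1$ and assume (C) or (W). For either boundary condition, every solution of (1.1) scatters, and its $L^5(\mathbb R;L^{10})$ norm is bounded in terms of its energy.*

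Star-shaped obstacles satisfy (C) with $p=|x|^2$, whatever their foci. Condition (C) implies non-trapping, since $(p\circ\gamma)''\ge2$. The non-reconcentration assumption of [LL] says that there are no foci, and (W) asks much less. Roughly, each point of a web must lie on a ray between two of its foci, which again belong to the web. Webs lie in the convex hull of $K$, because from a point outside the hull the directions that hit $K$ form a compact subset of an open half-sphere.

Theorem 1.2 falls short of the full conjecture. We do not know whether a non-trapping obstacle can carry a focal web, and we prove no scattering result for one that does and fails (C).

The proof follows the compactness/rigidity scheme of Kenig and Merle [KM]. Section 3 shows that nonlinear scattering in $\mathbb R^3$ cannot deflect a wave completely. Section 4 locates the points where a concentrated linear wave can refocus. In Section 5 we deduce that the concentration points of minimal non-scattering sequences form a focal web. We exclude them under (C) as well, and obtain a solution with compact flow. Section 6 rules it out without any multiplier.

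For the focusing Neumann problem, set
$$E_\Omega=\frac13\inf_{f\ne0}\frac{\|\nabla f\|_{L^2(\Omega)}^3}{\|f\|_{L^6(\Omega)}^3}.$$

**Theorem 1.3.** *Let $\iota=-1$, with the Neumann condition, and let $E(u_0,u_1)<E_\Omega$. Then $\|\nabla u_0\|_2^2\ne3E_\Omega$, and the following holds for every obstacle.*

1. *If $\|\nabla u_0\|_2^2<3E_\Omega$, then $u$ is global. Under (C) or (W), it scatters.*
2. *If $\|\nabla u_0\|_2^2>3E_\Omega$, then $u$ blows up in finite time.*

Let $E_W$ be the energy in $\mathbb R^3$ of the ground state $W=(1+|x|^2/3)^{-1/2}$. It was conjectured in [DL, §7.4] that the Neumann threshold is $E_W/2$. Together with known facts on the Sobolev constant, Theorem 1.3 answers this question.

**Corollary 1.4.** *The conjecture holds outside every convex obstacle. It fails whenever the mean curvature of $\partial\Omega$ is positive at some point (with the sign that is positive for the interior of a ball). In that case there are blow-up solutions with $E<E_W/2$ and $\|\nabla u_0\|_2^2<\frac12\|\nabla W\|_2^2$.*

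Several tools come from elsewhere. Obtaining analyticity from compactness goes back to Hale and Raugel [HR], and was combined with unique continuation in [JL, LaLo]. Section 3 also uses Angenent's parameter trick [An]. Lemma 4.1 and the comparison in Lemma 5.2 are close to arguments of [DL, LL]. Versions of Proposition 4.2 without foci, for the Dirichlet condition, are in [GG, LL]. In Section 6, Step 2 adapts an argument of Rauch [Ra], and Lemma 6.4 is a variant of the Carleman estimate in [Hö, §14.7].

### Notations

- $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ are the scalar product and norm of $\mathcal H$. We write $\|u\|_I=\|u\|_{L^5(I;L^{10})}$ and $\Box=\partial_t^2-\Delta$.
- $S(t)$ is the linear group. A *linear wave* is a finite energy solution of $\Box y=0$ with the boundary condition, identified with its data at $t=0$.
- $K\subset B_{R_0}$, and $\chi\in C_c^\infty(B_{R_0})$ equals $1$ near $K$.
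- A *free wave* $V$ is a linear wave on $\mathbb R^3$. Its amplitude is $|\xi|\widehat V(0,\xi)+i\widehat{\partial_tV}(0,\xi)$. For $\Theta\subset S^2$, the orthogonal projection $P_\Theta$ restricts the amplitude to $\{\xi/|\xi|\in\Theta\}$. We say that $V$ *has directions in* $\Theta$ if $P_\Theta V=V$.

We pass to subsequences without comment.

## 2. Preliminaries

### 2.1. Linear estimates

The following three results hold for both boundary conditions.

*Strichartz estimates.* For $0\in I$,
$$\sup_I\|\vec y\|+\|y\|_I+\|y\|_{L^{7/2}(I;L^{14})}\lesssim\|\vec y(0)\|+\|\Box y\|_{L^1(I;L^2)}.\tag{2.1}$$
This holds for $|I|\le1$ and every obstacle [BSS], and for all $I$ if $K$ is non-trapping [HMSSZ]. When $K$ may be trapping, we only use space-time norms on intervals of length at most $1$. By interpolation,
$$\|y\|_I^5\le\|y\|_{L^\infty L^6}^{3/2}\|y\|_{L^{7/2}L^{14}}^{7/2}.\tag{2.2}$$

*Local energy decay* [LP, MRS, Va]. If $K$ is non-trapping and the linear wave $y$ has data supported in $B_R$, then
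$$\|\vec y(t)\|_{H^1\times L^2(\Omega\cap B_R)}\le C_Re^{-c|t|}\|\vec y(0)\|.\tag{2.3}$$
In particular $S(t)f\rightharpoonup0$ as $|t|\to\infty$, for all $f\in\mathcal H$.

*Propagation of singularities* [MS]. Let $\psi\in C_c^\infty(\Omega)$ and let $\Theta\subset S^2$ be closed. Let $\mathcal N\subset\mathbb R\times\overline\Omega$ be an open set met by no ray that starts at time $0$ from $\operatorname{supp}\psi$ with direction in $\Theta$. If $f=P_\Theta f$, the linear wave with data $\psi f$ is smooth in $\mathcal N$, up to the boundary. By the closed graph theorem, this wave tends to $0$ in $C^1_{\rm loc}(\mathcal N)$ when $f\rightharpoonup0$.

### 2.2. Perturbative theory

Estimate (2.1) gives the usual local theory. A solution continues as long as its $L^5L^{10}$ norm is finite. If $K$ is non-trapping, small solutions satisfy $\|u\|_{\mathbb R}<\infty$, and this bound implies scattering.

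We also use the perturbation lemma (see [DL, §2.3]). Suppose that $\Box\tilde u+\iota\tilde u^5=e$ and $\|\tilde u\|_I\le M$, and that
$$\eta=\|e\|_{L^1(I;L^2)}+\|S(\cdot)(f-\vec{\tilde u}(0))\|_I$$
is small in terms of $M$. Then the solution $u$ with data $f$ exists on $I$, and $\|u-\tilde u\|_I\le C_M\eta$. All constants are unchanged when $\Omega$ is translated and dilated.

### 2.3. Admissible data

If $\iota=1$, we put $E_\Omega=\infty$ and call all data *admissible*. If $\iota=-1$, the condition is Neumann from now on, and $f=(f_0,f_1)$ is *admissible* when $E(f)<E_\Omega$ and $\|\nabla f_0\|_2^2<3E_\Omega$.

In the focusing case, $\|\nabla f_0\|_2^2\le3E_\Omega$ implies $\|f_0\|_6^6\le\|\nabla f_0\|_2^2$, and hence
$$\|f\|^2\le3E(f).\tag{2.4}$$
So $\|\nabla f_0\|_2^2\ne3E_\Omega$ when $E(f)<E_\Omega$, and the flow preserves admissibility. Inequality (2.4) is trivial for $\iota=1$.

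A stationary solution $Q$ satisfies $\|\nabla Q\|_2^2=-\iota\|Q\|_6^6$. Thus *the only admissible stationary solution is $0$*.

### 2.4. Frames

A *frame* is a sequence $(x_n,h_n)$. It rescales $u$ to $h_n^{1/2}u(h_nt,x_n+h_nx)$, which is defined on $\Omega_n=(\Omega-x_n)/h_n$. We use three kinds of frames, each with a limit domain $\Omega_\infty$.

- *Trivial:* $x_n=0$, $h_n=1$, and $\Omega_\infty=\Omega$.
- *Remote:* $|x_n|+h_n\to\infty$, and $\Omega_\infty=\mathbb R^3$.
- *Concentrating at $x\in\overline\Omega$:* $h_n\to0$ and $x_n\to x$. Either $\operatorname{dist}(x_n,K)/h_n\to\infty$ and $\Omega_\infty=\mathbb R^3$, or $x_n\in\partial\Omega$ and $\Omega_\infty$ is the half-space $\{z\cdot\nu(x)>0\}$.

Solutions on a half-space are identified with their even (Neumann) or odd (Dirichlet) extensions to $\mathbb R^3$.

A bounded sequence of $\mathcal H$ *converges in the frame*, weakly or strongly, if the rescaled triples $(f_0,\nabla f_0,f_1)$, extended by zero, do so in $L^6\times L^2\times L^2$. Weak limits belong to $\mathcal H(\Omega_\infty)$. Conversely, a dense subset of $\mathcal H(\Omega_\infty)$ consists of strong limits of restrictions to $\Omega_n$ of fixed $C_c^\infty$ pairs. (If the rescaled obstacle shrinks to a point, use that a point has zero capacity.) So every element of $\mathcal H(\Omega_\infty)$ is a strong limit.

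It follows that the Sobolev inequality of $\Omega$, and thus (2.4), holds on $\Omega_\infty$. Taking a half-space gives $E_\Omega\le E_W/2$ when $\iota=-1$.

**Lemma 2.1.** *Fix a frame and a compact interval $J\ni0$, and work in the rescaled variables.*

*(a) Let $u_n$ be linear or nonlinear solutions on $J$, bounded in energy and in $L^5L^{10}$, with $\vec u_n(0)\rightharpoonup\phi$. Let $U$ solve the same equation on $\Omega_\infty$ with data $\phi$. Then $u_n\to U$ in $L^2_{\rm loc}$, and $\vec u_n(s_n)\rightharpoonup\vec U(s)$ whenever $s_n\to s$.*

*(b) Let $\Box y_n=1_{\Omega_n}G$ with $G\in L^1L^2$, and let $\vec y_n(0)$ converge strongly. Then $y_n$ converges to the solution of the limit problem, strongly in energy uniformly on $J$, and in $L^5L^{10}$.*

*Proof.* For (a), use Rellich's theorem to pass to the limit in the weak formulation, with the compactly supported test functions above. Uniqueness identifies the limit. In (b), weak convergence follows in the same way. The identity $\|\vec y_n(s)\|^2=\|\vec y_n(0)\|^2+2\int_0^s\!\int G\,\partial_ty_n$ gives convergence of the norms, and hence strong convergence. Then use (2.1) and (2.2). ∎

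**Lemma 2.2.** *Let $f_n,g_n$ be bounded in $\dot H^1(\Omega)$. Suppose that in every frame where $g_n$ has a nonzero weak limit along a subsequence, the weak limits of $f_n$ along that subsequence have $L^6$ norm at most $\beta$. Then*
$$\limsup\int f_n^4g_n^2\le C\beta^4\limsup\|\nabla g_n\|_2^2.$$
*In particular, if $\|f_n\|_6\not\to0$, then $f_n$ has a nonzero weak limit in some frame.*

*Proof.* Extend $(f_n,g_n)$ to $\mathbb R^3$ and apply Gérard's profile decomposition [Gé]. Profiles that concentrate inside $K$ do not contribute on $\Omega$. The others are weak limits $(\varphi^j,\psi^j)$ in pairwise orthogonal frames, with $\sum\|\psi^j\|_6^2\lesssim\limsup\|\nabla g_n\|_2^2$. By orthogonality, the integral converges to $\sum\int(\varphi^j)^4(\psi^j)^2\le\beta^4\sum\|\psi^j\|_6^2$. ∎

## 3. Incoming and outgoing directions in $\mathbb R^3$

A finite energy solution $U$ on $\mathbb R^3$ with $\|U\|_{\mathbb R}<\infty$ is asymptotic to free waves $U_\pm$ as $t\to\pm\infty$.

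**Proposition 3.1.** *If $U_+$ and $U_-$ have directions in disjoint closed sets $\Theta_+$ and $\Theta_-$, then $U=0$.*

*Proof.* Let $\mathcal D$ be the retarded Duhamel operator. A solution $V$ with incoming wave $f$ satisfies $V=f-\iota\mathcal D(V^5)$ in $L^5L^{10}$. The linearization $I+5\iota\mathcal D(U^4\,\cdot)$ is invertible, as one sees by subdividing time. So near $f_0=U_-$, the solution $V$ is a real-analytic function of $f$. Its outgoing wave is $f+N(f)$, where
$$N(f)=-\iota\int_{\mathbb R}S(-t)(0,V^5(t))\,dt.$$
The derivative $N'(f_0)$ is compact. Indeed, linearized solutions $w$ are bounded in $L^5L^{10}\cap H^1_{\rm loc}(\mathbb R^4)$. The map $w\mapsto U^4w\in L^1L^2$ is then compact, by Rellich's theorem and approximation of $U^4$ by $C_c$ functions in $L^{5/4}L^{5/2}$.

Let $\Theta$ be a closed neighborhood of $\Theta_-$ that is disjoint from $\Theta_+$, and put $\Phi(f)=f+P_\Theta N(f)$. Rotations commute with the equation. For $\rho\in SO(3)$ near the identity, $P_\Theta\rho f_0=\rho f_0$ and $P_\Theta\rho U_+=0$. Hence $\Phi(\rho f_0)=0$.

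The operator $\Phi'(f_0)$ is Fredholm. By the Peter–Weyl theorem, some finite-dimensional rotation-invariant subspace has an orthogonal projection $\pi$ that is injective on $\ker\Phi'(f_0)$. Then $(\Phi'(f_0),\pi)$ has a bounded left inverse $\Lambda$. The map $f\mapsto\Lambda(\Phi(f),\pi f)$ has derivative $I$ at $f_0$, so it has a local analytic inverse $\Psi$. Therefore
$$\rho f_0=\Psi\big(\Lambda(0,\rho\pi f_0)\big).$$
The right side is analytic in $\rho$. By the group law, $\rho\mapsto\rho f_0$ is analytic on all of $SO(3)$.

If $\Theta_-=S^2$, then $U_+=0$ and so $U=0$. Otherwise, take a closed cap disjoint from $\Theta_-$, and any $g$ with directions in this cap. Then $\langle\rho f_0,g\rangle$ vanishes for $\rho$ near the identity, and hence for all $\rho$. The rotated caps cover $S^2$, so $f_0=0$ and $U=0$. ∎

## 4. Linear waves in remote and concentrating frames

In this section $y_n$ are linear waves whose data converge strongly, in a given frame, to those of a linear wave $Y$ on $\Omega_\infty$. This determines $y_n$ up to $o(1)$ in energy. The statements below may therefore be checked on a total set of waves $Y$.

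**Lemma 4.1.** *If the frame is remote, the energy of $y_n$ in any fixed ball tends to $0$ uniformly in time. Moreover $\|y_n(t_n)\|_6\to0$ whenever $|t_n|/h_n\to\infty$.*

*Proof.* Let $Y$ have $C_c^\infty$ data, and let $v_n$ be $Y$ written in the original variables. Recall that $Y$ is supported in $\{||t|-|x||\le C\}$, and that it is $O((1+|t|+|x|)^{-1})$ with all its derivatives. Take $\vec y_n(0)=(1-\chi)\vec v_n(0)$. Then $z_n=y_n-(1-\chi)v_n$ has zero data and source $G_n=-[\Delta,\chi]v_n$.

Suppose that $h_n$ is bounded. On a fixed ball, $\vec v_n(t)$ is $O(1/|x_n|)$ in $H^1\times L^2$, and it vanishes outside a set of times of bounded measure. So $\|G_n\|_{L^1L^2}\to0$.

Suppose that $h_n\to\infty$. On a fixed ball, $|\partial^\alpha v_n|\lesssim h_n^{-1/2-|\alpha|}$, and $v_n$ vanishes outside a set of times of measure $O(h_n)$. So $\|G_n\|_{L^\infty L^2}+\|\partial_tG_n\|_{L^1L^2}\to0$. In this case we integrate by parts in time in $\iint G_n\partial_tz_n$.

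In both cases the energy identity gives $\sup_t\|\vec z_n(t)\|\to0$. The conclusions now follow from the same properties of $v_n$. ∎

**Proposition 4.2.** *Let the frame concentrate at $x$, and let $t_n/h_n\to+\infty$. Assume that $K$ is non-trapping or that $t_n$ is bounded. Suppose that $y_n(t_n)$ has a nonzero weak limit in a second frame $(x_n',h_n')$. Then this frame concentrates at a point $x'$, and along a subsequence*
$$t_n\to t\in(0,\infty),\qquad P_{\Sigma(x;t,x')}Y\neq0.$$

*Proof.* We show that the weak limit vanishes in all other cases. In Steps 1 and 2 we may assume that $\vec y_n(0)$ is supported in a ball of center $x_n$ and radius $Ch_n$. Let $z_n$ be linear waves such that $\vec z_n(t_n)$ converges strongly in the second frame.

**Step 1: the second frame does not concentrate, or $t_n\to\infty$.** The product $\langle\vec y_n,\vec z_n\rangle$ does not depend on time. If the second frame is remote, the product tends to $0$ at time $0$ by Lemma 4.1. If it is not remote and $t_n\to\infty$, use (2.3). If it is trivial and $t_n$ is bounded, use Lemma 2.1(a).

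**Step 2: $t_n\to0$.** If $t_n/h_n'$ is bounded, then $h_n/h'_n\to0$. So $\vec y_n(0)\rightharpoonup0$ in the second frame, and Lemma 2.1(a) applies. We may thus assume $h_n'=o(t_n)$ and, by finite speed of propagation, $|x_n'-x_n|\le2t_n$.

Take $\vec z_n(t_n)$ supported in a ball of center $x_n'$ and radius $Ch_n'$, with limit $(Z_0,Z_1)$. Let $b$ be a smooth compactly supported vector field, tangent to $\partial\Omega$, such that $e=b(x)$ is a unit vector. With $\ell_n(\zeta)=(\zeta-x_n)\cdot e$, put
$$M(t)=\int(b\cdot\nabla y_n)\partial_tz_n+(b\cdot\nabla z_n)\partial_ty_n,$$
$$Q(t)=\int\ell_n\,(\partial_ty_n\partial_tz_n+\nabla y_n\cdot\nabla z_n)+tM(t).$$
Integrating by parts produces no boundary terms, for either boundary condition. We find $M'=O(1)$ and
$$Q'=\int((b-e)\cdot\nabla y_n)\partial_tz_n+((b-e)\cdot\nabla z_n)\partial_ty_n+tM'.$$
On $[0,t_n]$ the supports shrink to $x$, so $Q'=o(1)$. Since $Q(0)=O(h_n)$, we get $Q(t_n)/t_n\to0$.

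Let $(V_0,V_1)$ be the weak limit of $\vec y_n(t_n)$, and let $c=\lim\ell_n(x_n')/t_n$. We have shown that, for a dense set of $Z$,
$$\int c\,(V_1Z_1+\nabla V_0\cdot\nabla Z_0)+Z_1\partial_eV_0+V_1\partial_eZ_0=0.$$
Taking $Z_0=0$ gives $cV_1=-\partial_eV_0$. Taking $Z_1=0$ then gives $c^2\Delta V_0=\partial_e^2V_0$ on $\mathbb R^3$, after reflection if the limit domain is a half-space. The symbol $c^2|\xi|^2-(\xi\cdot e)^2$ vanishes only on a null set, so $V_0=0$.

**Step 3: $t_n\to t\in(0,\infty)$ and $P_\Sigma Y=0$, where $\Sigma=\Sigma(x;t,x')$.** Fix $\omega\notin\Sigma$, with $\omega\cdot\nu(x)\neq0$ if $x\in\partial\Omega$. Let $V$ be a free wave whose amplitude is smooth and compactly supported in a narrow open cone around $\omega$. Take $Y=V$, or, on a half-space, $V$ plus or minus its mirror image. Such waves are total in $\ker P_\Sigma$, however narrow the cones are. Let $v_n$ be $V$ written in the original variables.

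We claim that there is $s$, with $|s|<t$ and $x+s\omega\in\Omega$, such that
$$\vec y_n(s)=\psi\,\vec v_n(s)+o(1)\quad\text{in }\mathcal H.\tag{4.1}$$
Here $\psi\in C_c^\infty(\Omega)$ is supported as close as we wish to $x+s\omega$, provided the cone is narrow enough.

If $x\in\Omega$, take $s=0$. If $x\in\partial\Omega$, take $s$ small, with the sign of $\omega\cdot\nu(x)$, and put $\kappa=|\omega\cdot\nu(x)|/4$. For $\tau$ between $0$ and $s$, the ball of center $x_n+\tau\omega$ and radius $2\kappa|\tau|$ lies in $\Omega$. Let $\zeta_n$ be a cutoff to these balls, homogeneous of degree $0$ about $(0,x_n)$, and equal to $1$ on the balls of half the radius.

By non-stationary phase, $V$ and its derivatives decay rapidly outside $\{|z-\tau\omega|\le\kappa|\tau|\}$. So $\Box(\zeta_nv_n)$ has norm $O(1/A)$ in $L^1L^2$ on $\{Ah_n\le|\tau|\le|s|\}$. At $|\tau|=Ah_n$, the energy of $y_n-\zeta_nv_n$ tends to $0$ as $n\to\infty$ and then $A\to\infty$. This follows from Lemma 2.1(b), since the mirror image of $V$ has left the half-space by then. The energy estimate now gives (4.1).

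A ray that is at $x+s\omega$ at time $s$, with direction $\omega$, is also a ray from $x$ with direction $\omega$. So it is not at $x'$ at time $t$. Since limits of rays are rays, the rays with nearby data avoid a neighborhood of $(t,x')$. By (4.1) and propagation of singularities, $\vec y_n(t_n)$ tends to $0$ strongly near $x'$. ∎

## 5. Construction of a compact flow solution

### 5.1. Two consequences of minimality

Let $I_n\ni0$ be intervals. We assume either that $|I_n|\to0$, or that $I_n=\mathbb R$ and $K$ is non-trapping. Let $E_*\in(0,E_\Omega)$ have the following property:

$(*)$ Admissible data with $\limsup E<E_*$, prescribed at any times of $I_n$, generate for large $n$ solutions on $I_n$ with $\|\cdot\|_{I_n}$ bounded.

A *minimal sequence* is a sequence of admissible solutions $u_n$ on $I_n$ such that
$$\limsup E(\vec u_n)\le E_*,\qquad\|u_n\|_{I_n\cap\mathbb R_+}\to\infty,\qquad\|u_n\|_{I_n\cap\mathbb R_-}\to\infty.$$
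Apply (2.1) and (2.2) on the interval $[0,\tau_n]$ where $\|u_n\|_{[0,\tau_n]}=1$. Lemma 2.2 then gives times $t_n\ge0$ such that
$$\|u_n\|_{[0,t_n]}\le1\quad\text{and}\quad\vec u_n(t_n)\text{ has a nonzero weak limit in some frame.}\tag{5.1}$$
The sequence $u_n(t_n+\cdot)$ is again minimal.

**Lemma 5.1.** *Let $u_n$ be minimal, and let $J_n=I_n\cap[t_n,\infty)$ satisfy $\|u_n\|_{J_n}\to\infty$. If $y_n$ are bounded linear waves with $\sup_{J_n}\|y_n\|_6\to0$, then $\langle\vec u_n(t_n),\vec y_n(t_n)\rangle\to0$.*

*Proof.* Suppose that the product tends to $c\ne0$, say $c>0$. For small fixed $\varepsilon>0$, the data $\vec u_n(t_n)-\varepsilon\vec y_n(t_n)$ are admissible, by (2.4). Their energy is $E(\vec u_n)-\varepsilon c+O(\varepsilon^2)+o(1)$, so $(*)$ applies to them. Since $\|y_n\|_{J_n}\to0$ by (2.2), the perturbation lemma bounds $\|u_n\|_{J_n}$. This is a contradiction. ∎

**Lemma 5.2.** *Let $u_n$ be minimal, with $\vec u_n(0)\rightharpoonup\phi\ne0$ in a frame. Let $U$ be the solution on $\Omega_\infty$ with data $\phi$.*

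*(a) We have $0<E(\phi)\le E_*$. If $E(\phi)=E_*$, the convergence is strong.*

*(b) If $J\ni0$ is a compact interval in the lifespan of $U$, then $\|u_n\|_{I_n\cap h_nJ}$ is bounded. In the trivial frame, one may take $J=\mathbb R$ if $\|U\|_{\mathbb R}<\infty$.*

*(c) If the frame is not trivial, then $\|U\|_{\mathbb R}<\infty$. If $y_n\to Y$ as in Section 4, and $A_n\to\infty$ slowly enough, then*
$$\langle\vec u_n,\vec y_n\rangle(A_nh_n)\to\langle U_+,Y\rangle,\qquad\|u_n\|_{I_n\cap[A_nh_n,\infty)}\to\infty.$$

*Proof.* Work in the rescaled variables. Take $\phi_n\to\phi$ strongly, and put $r_n=\vec u_n(0)-\phi_n$. Each quadratic term of the energy splits by weak convergence, and the $L^6$ term splits by the Brezis–Lieb lemma. So $E(r_n)=E(\vec u_n)-E(\phi)+o(1)$, and (2.4) applies to both $r_n$ and $\phi$. This gives (a).

By $(*)$, the solutions $w_n$ with data $r_n$ are bounded in $L^5L^{10}$. By Lemma 2.1(a), they tend to $0$ in $L^2_{\rm loc}$. Let $\Phi_n$ solve $\Box\Phi_n=-\iota1_{\Omega_n}U^5$ with data $\phi_n$. By Lemma 2.1(b), $\Phi_n\to U$ in $L^5(J;L^{10})$. In the trivial frame, we simply take $\Phi_n=U$.

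The function $\Phi_n+w_n$ has the same data as $u_n$. It solves (1.1) up to an error whose $L^1L^2$ norm is at most
$$o(1)+C\|U^4w_n\|_{L^1L^2}+C\|Uw_n^4\|_{L^1L^2}.$$
This tends to $0$. To see it, approximate $U$ by $C_c$ functions, and note that $w_n\to0$ locally in $L^4L^8$ by interpolation. The perturbation lemma gives (b).

In (c), the bound on $U$ comes from [BG] if $\iota=1$. If $\iota=-1$, the extension of $U$ to $\mathbb R^3$ has energy at most $2E_*<E_W$, and its gradient satisfies $\|\nabla U(0)\|_2^2\le6E_*<\|\nabla W\|_2^2$. So [KM] applies. By (b) and Lemma 2.1,
$$\langle\vec u_n,\vec y_n\rangle(Ah_n)\to\langle\vec U(A),\vec Y(A)\rangle$$
for each $A$. Let $A\to\infty$ and use a diagonal argument. ∎

### 5.2. Bounds on short intervals

**Proposition 5.3.** *For every obstacle and every $E<E_\Omega$, admissible solutions of energy at most $E$ are global. They satisfy $\|u\|_I\le C(E)$ whenever $|I|\le1$.*

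*Proof.* Let $E_*$ be the supremum of the energies for which a uniform bound holds on all sufficiently short intervals. It is positive by the small data theory. If $E_*<E_\Omega$, there is a minimal sequence with $|I_n|\to0$. By (5.1), we may assume that $\vec u_n(0)$ has a nonzero weak limit in some frame.

By Lemma 5.2(b), this frame is not trivial, and $h_n\to0$. Take $Y=U_+$ in Lemma 5.2(c). Lemma 4.1, or Proposition 4.2 with Lemma 2.2, shows that $\|y_n(t)\|_6\to0$ uniformly on $I_n\cap[A_nh_n,\infty)$. Lemma 5.1 then gives $U_+=0$, a contradiction. ∎

### 5.3. The concentration points form a web

From now on $K$ is non-trapping and $I_n=\mathbb R$. Let $E_*$ be the supremum of the $E<E_\Omega$ for which $\|u\|_{\mathbb R}$ is uniformly bounded over admissible solutions of energy at most $E$. We assume that $E_*<E_\Omega$, so that minimal sequences exist. The class of minimal sequences is invariant under time reversal. By Proposition 5.3, it is also invariant under bounded time translations.

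A minimal sequence has no nonzero weak limit in a remote frame. Indeed, Lemmas 4.1, 5.1 and 5.2(c) would give $U_+=0$.

If the frame in Lemma 5.2 concentrates at $x$, we call $U$ a *bubble at $x$*, of *size* $\|U(0)\|_6$. Let $F$ be the set of points at which some minimal sequence has a bubble.

**Lemma 5.4.** *Let $U$ be a bubble at $x$, and let $Y$ be a linear wave on $\Omega_\infty$ of norm $1$. Call a pair $(t,x')\in(0,\infty)\times F$ relevant if $P_{\Sigma(x;t,x')}Y\neq0$. Suppose that, for each relevant pair, $t<1$ and all bubbles at $x'$ have size at most $\beta$. Then*
$$|\langle U_+,Y\rangle|\le C\beta,$$
*where $C$ depends only on $\Omega$ and $E_*$. In particular, $\langle U_+,Y\rangle=0$ if no pair is relevant.*

*Proof.* Let $y_n$ and $A_n$ be as in Lemma 5.2(c), with $A_nh_n\to0$. Put $m_n(t)=\int u_n^4y_n^2$. Apply Lemma 2.2 and Proposition 4.2 along arbitrary bounded sequences of times. We obtain, for every $T$,
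$$\limsup_n\sup_{[A_nh_n,1]}m_n\le C\beta^4,\qquad\sup_{[1,T]}m_n\to0.$$
The equations give
$$\frac d{dt}\Big(\langle\vec u_n,\vec y_n\rangle+\iota\int u_n^5y_n\Big)=5\iota\int u_n^4y_n\,\partial_tu_n.$$
By Hölder's inequality, $|\int u_n^5y_n|\lesssim m_n^{1/2}$, and on any interval
$$\|u_n^4y_n\|_{L^1L^2}\le\sup m_n^{1/4}\,\|u_n\|_{L^{7/2}L^{14}}^3\|y_n\|_{L^{7/2}L^{14}}^{1/2}.$$
By Proposition 5.3 and (2.1), the last two factors are bounded on bounded intervals. So $\langle\vec u_n,\vec y_n\rangle$ changes by at most $C\beta+o(1)$ between the times $A_nh_n$ and $T$.

The same holds with $T=T_n$ tending to infinity slowly, and we can arrange that $\|u_n\|_{[T_n,\infty)}\to\infty$. By Proposition 4.2 and Lemma 2.2, $\sup_{t\ge T_n}\|y_n\|_6\to0$. Lemma 5.1 shows that the product tends to $0$ at time $T_n$. ∎

**Proposition 5.5.** *The set $F$ is empty or is a focal web.*

*Proof.* Let $U$ be a bubble at $x$. If $P_{\Gamma_F(x)}Y=0$, no pair is relevant for $Y$. So $U_+$ has directions in $\Gamma_F(x)$. By time reversal, $U_-$ has directions in $-\Gamma_F(x)$. By Proposition 3.1, these two sets intersect. ∎

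### 5.4. Obstacles with a convex function

**Proposition 5.6.** *Under (C), the set $F$ is empty.*

*Proof.* Suppose not. By Proposition 5.5, $F$ is bounded, so $p_*=\sup_Fp$ is finite.

For $x\in\overline\Omega$, let $e$ be the direction of $\nabla p(x)$, or of its tangential part if $x\in\partial\Omega$. If that vector is zero, let $e$ be any unit vector, tangent if $x\in\partial\Omega$. A ray from $x$ whose direction $\omega$ has $\omega\cdot e\ge0$ satisfies
$$p(\gamma(t))\ge p(x)+t^2.\tag{5.2}$$
Let $P^\pm$ be the projection on the directions with $\pm\omega\cdot e\ge0$. For $0<\delta<1$, let $\beta_\delta$ be the supremum of the sizes of the bubbles located in $\{p\ge p_*-\delta^2\}$. It is positive, because each time translate of a bubble is a bubble at the same point.

**Step 1: $\beta_\delta\to0$ as $\delta\to0$.** Otherwise, a diagonal argument gives a minimal sequence and a point $x$ with $p(x)=p_*$, such that $\|u_n(0)\|_6$ stays bounded below on balls shrinking to $x$. Apply Lemma 2.2, taking for $g_n$ a cutoff of $u_n(0)$ to these balls. We obtain a bubble $U$ at $x$.

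By (5.2), no pair is relevant for waves $Y=P^+Y$. So $P^+U_+=0$ and, by time reversal, $P^-U_-=0$. The momentum in the direction $e$ is then negative for $U_+$ and positive for $U_-$. This contradicts conservation of momentum.

**Step 2: short focal times require nearly tangent rays.** Fix $\theta>0$. Let $t\le\delta$, with $\delta$ small in terms of $\theta$, and let $\bar x$ be a boundary point nearest to $x$. We claim that $\Sigma(x;t,x')$ is countable outside the band $\{|\omega\cdot\nu(\bar x)|\le\theta\}$.

Indeed, rays with directions outside the band reflect at most once before time $t$, and do so transversally. After dilation by $1/t$, the boundary is $C^2$-close to a plane. So $\omega\mapsto\gamma(t)$ is an immersion on the reflected directions. It is injective on the others. This proves the claim.

**Step 3: conclusion.** Take a bubble $U$ at a point $x$ with $p(x)\ge p_*-\delta^2$, of size at least $\beta_\delta/2$. Since $\|U\|_{L^\infty L^6}\lesssim\beta_\delta$, inequality (2.2) and Proposition 5.3 give $\|U\|_{\mathbb R}^5\lesssim\beta_\delta^{3/2}$. By Duhamel's formula,
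$$\vec U(0)=P^+U_++P^-U_-+O(\beta_\delta^{3/2}).$$
By (5.2), the pairs relevant for $Y=P^+Y$ satisfy $t\le\delta$ and $p(x')\ge p_*-\delta^2$. Lemma 5.4 and Step 2 show that $P^+U_+$ has norm $O(\beta_\delta)$ and has directions in the band. The same holds for $P^-U_-$.

Now use the inequality $\|f\|_6\lesssim\prod_{j=1}^3\|\partial_jf\|_2^{1/3}$, with $\nu(\bar x)$ as one of the axes. It gives
$$\beta_\delta/2\le\|U(0)\|_6\le C\theta^{1/3}\beta_\delta+C\beta_\delta^{3/2}.$$
By Step 1, this is impossible when $\theta$ and then $\delta$ are small. ∎

### 5.5. The critical solution

**Theorem 5.7.** *Assume (C) or (W). If $E_*<E_\Omega$, there is a global admissible solution of energy $E_*$ whose trajectory has compact closure in $\mathcal H$.*

*Proof.* We have $F=\emptyset$, so for every minimal sequence the frame in (5.1) is trivial. Let $\phi$ be the weak limit. If $E(\phi)<E_*$, Lemma 5.2(b) with $J=\mathbb R$ bounds $\|u_n\|_{\mathbb R}$, which is false. So $E(\phi)=E_*$, and $\vec u_n(t_n)\to\phi$ strongly. By the perturbation lemma, the solution $u_c$ with data $\phi$ has infinite norm on both half-lines.

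For any times $s_n$, the sequence $u_c(s_n+\cdot)$ is minimal. So there are $t_n\ge0$ with $\|u_c\|_{[s_n,s_n+t_n]}\le1$ such that $\vec u_c(s_n+t_n)$ converges strongly. The solution $v$ issued from the limit again has infinite norm in the past. Choose $T$ with $\|v\|_{[-T,0]}=2$. Continuity of the flow gives $t_n\le T$ for large $n$. Thus $t_n\to t$ along a subsequence, and $\vec u_c(s_n)\to\vec v(-t)$. ∎

## 6. Rigidity

**Theorem 6.1.** *Let $K$ be non-trapping and $\iota=\pm1$. Every nonempty compact set $\mathcal A\subset\mathcal H$ invariant under the flow of (1.1) contains a stationary solution.*

### 6.1. Preliminaries

**Lemma 6.2.** *Each $f\in\mathcal H$ is a sum $f^++f^-$ such that the linear waves $y^\pm$ with data $f^\pm$ satisfy $\|f^\pm\|\lesssim\|f\|$ and*
$$\|\partial_ty^\pm(t)\|_{L^2(|x|\le|t|-a)}\lesssim e^{-ca}\|f\|\qquad(\pm t\ge0,\ a\ge0).$$

*Proof.* First let $y$ have data supported in $B_{R_0}$. Then $(1-\chi)y$ solves the wave equation on $\mathbb R^3$, with a source supported in $B_{R_0}$ that decays exponentially by (2.3). By Huygens' principle, the region $|x|\le t-a$ sees only the source at times $s\ge a-R_0$. This proves the bound for $y$, in both time directions.

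In general, write $(1-\chi)f=g^++g^-$ orthogonally, where the free wave $v^\pm$ with data $g^\pm$ vanishes for $|x|<\pm t$ [LP]. For $\pm t\ge0$, the function $(1-\chi)v^\pm$ solves the linear equation on $\Omega$ with a source supported in $\{|t|,|x|\le R_0\}$. By Duhamel's formula and the first case, the bound holds for the data $(1-\chi)g^\pm$. The remainder $f-(1-\chi)(g^++g^-)$ is supported in $B_{R_0}$, and we add it to $f^+$. ∎

Let $D_\tau=\{(t,x)\in\mathbb R\times\Omega:|x|\ge|t-\tau|-1\}$, and put
$$\|w\|_{\mathcal X}=\sup_\tau\big(\|\vec w(\tau)\|+\|1_{D_\tau}w\|_{L^5L^{10}}\big),\qquad\|G\|_{\mathcal Y}=\sup_\tau\|1_{D_\tau}G\|_{L^1L^2}.$$
Hölder's inequality gives $\|w_1\cdots w_5\|_{\mathcal Y}\le\prod\|w_j\|_{\mathcal X}$.

**Lemma 6.3.** *Let $\vec w\in C(\mathbb R;\mathcal H)$ solve $\Box w=G$ with the boundary condition. Assume that the time mollifications of $\vec w$ have precompact range. Then $\|w\|_{\mathcal X}\lesssim\|G\|_{\mathcal Y}$.*

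*Proof.* By mollification, we may assume that $\vec w$ itself has precompact range. Then $\langle\vec w(t),\vec y^\pm(t)\rangle\to0$ as $t\to\pm\infty$. Hence
$$\langle\vec w(0),f^\pm\rangle=-\int_0^{\pm\infty}\!\!\int G\,\partial_ty^\pm.$$
Split the domain of integration into $\{|x|>|t|\}\subset D_0$ and the regions $\{k\le\pm t-|x|<k+1\}\subset D_{\pm k}$, for $k\ge0$. Lemma 6.2 gives $\|\vec w(0)\|\lesssim\|G\|_{\mathcal Y}$. By finite speed of propagation, $w$ is determined on $D_0$ by $\vec w(0)$ and $1_{D_0}G$. Apply (2.1), and translate in time. ∎

**Lemma 6.4.** *Let $\tau\in\mathbb R\setminus\{0\}$, let $k\ge0$ be an integer, and write $r=|x|$. If $z\in H^2(\mathbb R^3)$ vanishes near $0$, then*
$$(k+1)\|r^kz\|_2\le3\|r^{k+2}(\Delta+\tau^2)z\|_2.$$

*Proof.* Let $g=(\Delta+\tau^2)z$, and assume that the right side is finite. We may assume that $z$ is a radial function times a spherical harmonic of degree $l$.

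First let $z$ have compact support. Put $r=e^s$, $\lambda=k+1$ and $\mu=l+\frac12$. Let $\phi(s)$ and $G(s)$ be the radial parts of $r^{\lambda+1/2}z$ and $r^{\lambda+5/2}g$. Then
$$G=L\phi-2\lambda\phi',\qquad L=\partial_s^2+\lambda^2-\mu^2+q,\qquad q=\tau^2e^{2s}.$$
Since $q'=2q$,
$$\|G\|^2=\|L\phi\|^2+4\lambda^2\|\phi'\|^2+4\lambda\int q|\phi|^2.$$
We also have
$$(\lambda^2-\mu^2)\|\phi\|^2=\langle L\phi,\phi\rangle+\|\phi'\|^2-\int q|\phi|^2,\qquad|\lambda^2-\mu^2|\ge\lambda/2.$$
Thus $\frac\lambda2\|\phi\|^2\le\|G\|\|\phi\|+\|G\|^2/(4\lambda)$. This gives $\lambda\|\phi\|\le3\|G\|$, which is the claim.

In general, the radial part $\zeta$ of $rz$ solves $\zeta''+(\tau^2-l(l+1)r^{-2})\zeta=\tilde g$, where $\tilde g$ is the radial part of $rg$. Moreover $\zeta,\zeta'\in L^2(dr)$. Since $\tau\neq0$, Gronwall's lemma from infinity gives $|\zeta|+|\zeta'|\lesssim_{\tau,l}\int_r^\infty|\tilde g|$ for large $r$. By Hardy's inequality, $r^{k+1}(|\zeta|+|\zeta'|)\in L^2(dr)$. So we may cut off $z$ at $r\sim N$ and let $N\to\infty$. ∎

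### 6.2. Proof of Theorem 6.1

Let $u$ be any solution with data in $\mathcal A$. All constants below depend only on $\mathcal A$ and $\Omega$.

Let $\varepsilon>0$. By compactness, finite speed of propagation and the small data theory, there is $R>R_0$ with the following property. On each cone $\{|x|\ge R+|t-\sigma|\}$, the solution $u$ coincides with a solution on $\mathbb R^{1+3}$ whose energy and Strichartz norms are at most $\varepsilon$. The two cones with $\sigma=\tau\pm(R+1)$ cover $D_\tau\cap\{|x|\ge2R+1\}$.

The rest of $D_\tau$ lies in $\{|t-\tau|\le2R+2\}$. On this slab, the functions $u(\tau+\cdot)$ form a precompact family in $L^5L^{10}$. So $u\in\mathcal X$. Moreover, $u$ is the sum of a bounded function supported in $\{|x|\le2R+1\}$ and of a function whose $L^5L^{10}$ norm on each $D_\tau$ is $O(\varepsilon)$. Hence, if $q$ is a product of four time translates of $u$,
$$\|qw\|_{\mathcal Y}\le C\varepsilon\|w\|_{\mathcal X}+C_\varepsilon\|w\|_{L^\infty L^2}.\tag{6.1}$$

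**Step 1: analyticity in time.** Put $a_k=\|\partial_t^ku\|_{\mathcal X}$, and assume that $a_0,\dots,a_{k-1}$ are finite. Let $w$ be a difference quotient in time of $\partial_t^{k-1}u$. Then $\|w\|_{L^\infty L^2}\le a_{k-1}$.

By Leibniz's rule, $\Box w$ is a sum of terms $qw$ as in (6.1), and of terms bounded in $\mathcal Y$ by $a_0,\dots,a_{k-1}$. The time mollifications of $\vec w$ are convolutions of $\vec u$ with test functions, so they have precompact range. Lemma 6.3 and (6.1), with $\varepsilon$ small, bound $\|w\|_{\mathcal X}$ uniformly in the step of the difference quotient. So $a_k<\infty$.

The same argument for $w=\partial_t^ku$ gives, with $b_k=a_k/k!$,
$$b_k\le Cb_{k-1}+C\sum_{\substack{k_1+\dots+k_5=k\\k_j<k}}b_{k_1}\cdots b_{k_5}.$$
The sums $B_N(z)=\sum_{k=1}^Nb_kz^k$ therefore satisfy $B_N\le Cz(1+B_N)+C(B_N^2+B_N^5)$ for $z\ge0$. By continuity in $z$, they are bounded uniformly in $N$ for small $z$. Thus $u$ extends holomorphically to a strip $|\operatorname{Im}t|<\sigma_0$, with bounds in $\mathcal X$.

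Sobolev's inequality in time bounds $u(t)$ in $L^{10}$. So $\Delta u=\partial_t^2u+\iota u^5$ is bounded in $L^2$. By interior elliptic estimates and Cauchy's formula, $u$, its time derivatives and $\nabla u$ are bounded on a smaller strip, at any fixed positive distance from $K$.

**Step 2: $|u(t,x)|\lesssim1/|x|$ for large $|x|$.** The function $(1-\chi)u$ solves the wave equation on $\mathbb R^3$ with a bounded source, equal to $-\iota u^5$ outside $B_{R_0}$. By compactness, the free wave with data $(1-\chi)\vec u(-T)$ at time $-T$ tends weakly to $0$ as $T\to\infty$. Put $R_1=2R+1$ and $g(y)=u(t-|x-y|,y)$. Kirchhoff's formula gives, for $|x|\ge R_1$,
$$|u(t,x)|\le\frac{C_R}{|x|}+\int_{|y|\ge R_1}\frac{|g(y)|^5}{|x-y|}\,dy.$$

The backward light cone from $(t,x)$ lies in $D_{t-|x|}$. So, for $|y|\ge R_1$, we have $|g|\le|g_1|+|g_2|$, where $g_1$ and $g_2$ are the traces on this cone of two of the small solutions above. The energy flux identity gives $\|g_j\|_{\dot H^1(\mathbb R^3)}\lesssim\varepsilon$. By the inequalities of Sobolev and Hardy,
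$$\int\frac{g_j^4}{|y-y_0|}\,dy\lesssim\varepsilon^4\qquad\text{for every }y_0.$$

Let $\varpi(x)=\min(|x|,N)$, and let $M_N$ be the supremum of $\varpi|u|$ over all $t$ and all $|x|\ge R_1$. It is finite by Step 1. Since
$$\frac{\varpi(x)}{\varpi(y)|x-y|}\le\frac1{|x-y|}+\frac1{|y|},$$
we get $M_N\le C_R+C\varepsilon^4M_N$. Take $\varepsilon$ small and let $N\to\infty$.

**Step 3: vanishing far from the obstacle.** By the Krylov–Bogolyubov theorem, $\mathcal A$ carries an invariant probability measure $m$. The flow acts on $H=L^2(\mathcal A,m)$ as a unitary group $e^{itT}$.

Regard $u(0,x)$ and $w(x)=\partial_tu(0,x)$ as functions of the initial data, that is, as elements of $H$. Then $w=iTu(0,\cdot)$, so $w(x)\perp\ker T$. The equation gives
$$(\Delta+T^2)w=qw,\qquad q=5\iota u(0,\cdot)^4,\qquad\|q(x)\|_{L^\infty(m)}\lesssim r^{-4}\quad(r\ge R_1).$$
Let $\zeta$ be a cutoff, equal to $0$ for $r\le R_1$ and to $1$ for $r\ge R_1+1$. By Step 1, $z=\zeta w$ belongs to $H^2(\mathbb R^3;H)$.

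By the spectral theorem, $T$ is multiplication by a real function $\tau$ on some $L^2$ space, and $z$ vanishes where $\tau=0$. We apply Lemma 6.4 pointwise and integrate. With norms in $L^2(\mathbb R^3;H)$, this gives
$$(k+1)\|r^kz\|\le C\|r^{k-2}z\|+C(R_1+1)^{k+2}.$$
By induction, all these norms are finite. For large $k$ the first term on the right is absorbed. Letting $k\to\infty$, we find $z=0$ for $r>R_1+1$.

Since $m$ is invariant, $m$-almost every solution satisfies $\partial_tu=0$ on $\{r>R_1+1\}$ at all rational times, and hence at all times.

**Step 4: conclusion.** For such a solution, put $v(s,x)=\partial_tu(is,x)$, with $|s|$ small. This function solves the elliptic equation
$$(\partial_s^2+\Delta)v=5\iota\,u(is,x)^4\,v,$$
whose potential is locally bounded. By analyticity in time, $v$ vanishes for $|x|>R_1+1$. Since $\Omega$ is connected, elliptic unique continuation [Hö, §17.2] gives $v\equiv0$. By analyticity again, $\partial_tu\equiv0$. ∎

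*Proof of Theorem 1.2.* Suppose that $E_*<E_\Omega$. By Theorems 5.7 and 6.1, there is an admissible stationary solution of energy $E_*>0$. This contradicts §2.3. So $E_*=E_\Omega$, which gives the uniform bound and scattering. ∎

## 7. Focusing case

### 7.1. Global existence and scattering

Sections 2 to 6 apply to both signs of $\iota$. Global existence in Theorem 1.3(1) is Proposition 5.3. Scattering follows from the equality $E_*=E_\Omega$, which the last proof gives for $\iota=-1$ as well.

### 7.2. Blow-up

We follow the localized form of Levine's argument in [KM]. Under the assumptions of Theorem 1.3(2), §2.3 shows that $\|\nabla u(t)\|_2^2>3E_\Omega$ throughout the lifespan. Suppose that $u$ exists for all $t\ge0$.

Let $\varphi\in C_c^\infty$ satisfy $0\le\varphi\le1$ and $\varphi=1$ on $B_2$. Put $y(t)=\int\varphi(x/R)u^2$. As $R\to\infty$, we have $y(0)=o(R^2)$ and $y'(0)=o(R)$. By finite speed of propagation and the small data theory, the energy and the $L^6$ norm of $u$ in $\{|x|\ge2R\}$ are $o(1)$ for $0\le t\le R$. On this interval, for some $c>0$ independent of $R$,
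$$y''=8\int\varphi(x/R)(\partial_tu)^2+4\|\nabla u\|_2^2-12E(\vec u)+o(1)\ge8\int\varphi(x/R)(\partial_tu)^2+c.$$
Hence $yy''\ge2(y')^2$.

At $t_0=R/4$ we have $y'(t_0)\ge cR/5$ and, by convexity, $y(t_0)\le y(0)+t_0y'(t_0)$. The concave function $1/y$ must then vanish by the time $t_0+y(t_0)/y'(t_0)\le R/2+o(R)$. This is a contradiction, and Theorem 1.3 is proved.

### 7.3. The value of the threshold

The threshold $E_\Omega$ is sharp for energy trapping. Let $\varphi$ nearly minimize the Sobolev quotient, normalized so that $\|\nabla\varphi\|_2^2=\|\varphi\|_6^6$. Along the path $(\lambda\varphi,0)$, $\lambda\ge0$, the maximal energy is as close to $E_\Omega$ as we wish. Given $\lambda>1$, and $\varphi$ close enough to optimal, the data $(\lambda\varphi,0)$ satisfy the assumptions of Theorem 1.3(2). So there are blow-up solutions with $E<E_\Omega$ and with $\|\nabla u_0\|_2^2$ arbitrarily close to $3E_\Omega$.

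*Proof of Corollary 1.4.* We saw in §2.4 that $E_\Omega\le E_W/2$.

If $K$ is convex, bounded subsets of $\Omega$ satisfy the relative isoperimetric inequality of a half-space [CGR]. By the coarea formula, symmetrization onto a half-space does not increase $\|\nabla f\|_2$. So $E_\Omega=E_W/2$. A convex obstacle satisfies (C), and Theorem 1.3 gives the dichotomy.

If the mean curvature is positive at a point, truncated ground states concentrating at that point have a Sobolev quotient strictly below that of a half-space [AM, Wa]. So $E_\Omega<E_W/2$. Since $\|\nabla W\|_2^2=3E_W$, the blow-up solutions constructed above have the stated properties. ∎
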